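\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\So}{\mathbb S^1}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}

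\begin{document}

\title[Anisotropic Ginzburg-Landau vortex dynamics]{The motion law of vortices for the anisotropic Ginzburg-Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parabolic system
\begin{align*}
|\ln\e|^{-1}\partial_t u=(1-\delta)\Delta u+2\delta\nabla(\dv u)+\e^{-2}(1-|u|^2)u
\end{align*}
describes the relaxation of a liquid crystal film with splay and bend constants $1\pm\delta$. For every anisotropy $0<|\delta|<1$ we derive the motion law of its vortices of degree $\pm1$ as $\e\to0$, up to the first collision. The vortices are driven by the stress of an anisotropic harmonic map, and the two signs have different, explicit friction coefficients. For generic boundary data and well-prepared initial data they follow a gradient flow of the renormalized energy. In the plane the motion of a vortex-antivortex pair is computed exactly: the positive vortex is always the faster one, by a factor which is unbounded as $|\delta|\to1$.
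\end{abstract}

\maketitle

\section{Introduction}

We are interested in the motion of vortices, as $\e\to0$, for solutions $u(t)\colon\Omega\subset\R^2\to\R^2\simeq\mathbb C$ of
\begin{align}\label{eq:flow}
\frac1L\,\partial_tu=\cL u+\frac1{\e^2}(1-|u|^2)u,\qquad \cL u=(1-\delta)\Delta u+2\delta\nabla(\dv u),
\end{align}
where $L=|\ln\e|$ and $|\delta|<1$. This is a gradient flow of $E_\e(u;\Omega)=\int_\Omega e_\e(u)$, with
\begin{gather*}
e_\e(u)=\frac12S(\nabla u):\nabla u+\frac{W(u)}{\e^2},\\
S(X)=(1-\delta)X+2\delta(\tr X)\Id,\qquad W(u)=\frac14(1-|u|^2)^2 .
\end{gather*}
For unit vector fields we drop the index $\e$. The density is then Frank's, $e(u)=\frac{1+\delta}2(\dv u)^2+\frac{1-\delta}2(\curl u)^2$. The model is used for smectic-$C^*$ films \cite{CP} and nematic umbilics \cite{CVDK}. Replacing $u$ by $iu$ changes the sign of $\delta$ in \eqref{eq:flow}, so all results are stated for $0<\delta<1$.

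For $\delta=0$ the motion law is classical. After formal work of Neu \cite{Neu} and E \cite{E}, Lin \cite{Lin} and Jerrard and Soner \cite{JS} proved that vortices of degree $\pm1$ follow the gradient flow $\pi\dot a=-\nabla\cW(a)$ of the renormalized energy of \cite{BBH}. See \cite{SS} for a variational proof and \cite{BOS,Ser} for collisions. Two features are special to this case. The limiting phase solves a linear equation. And the flux of energy, which gives the velocity of a vortex, is proportional to the divergence of the stress, which gives the force.

For $\delta\ne0$ both features are lost, and so is the maximum principle. To our knowledge, the rigorous results on vortices concern only the static problem. Colbert-Kelly and Phillips \cite{CP} described minimizers of positive degree. Kowalczyk, Lamy and Smyrnelis \cite{KLS} constructed entire vortices of negative degree for small $\delta$. Golovaty, Mironescu and Sternberg \cite{GMS} found the leading order of the minimal energy in negative degree, and showed for small $\delta$ that the vortices of minimizers are simple. In physics, it has been observed that unequal elastic constants make positive defects faster than negative ones, and this was explained formally by computing the dissipation of a translating defect \cite{BICS}; see also \cite{CVDK,RMG} and the review \cite{SB}.

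We prove the motion law in the whole range of $\delta$. Its coefficients are as follows. Let
\begin{align*}
K(\psi)=1+\delta\cos2\psi,\qquad q(\psi)=\sqrt{1+\frac{\kappa}{K(\psi)}},
\end{align*}
where $\kappa>0$ is the unique number such that $\int_0^{2\pi}d\psi/q=\pi$. The energy and the friction of a vortex of degree $\pm1$ are
\begin{align}\label{eq:const}
c_+=(1-\delta)\pi,\quad c_-=\int_0^{2\pi}\frac{K(q-1)^2}{q}d\psi,\qquad
m_+=\pi,\quad m_-=\int_0^{2\pi}\frac{(q-1)^2}{q}d\psi .
\end{align}
We fix degrees $d_1,\dots,d_N\in\{\pm1\}$, write $c_j,m_j$ for the corresponding constants, and set $c_*=\sum c_j$. A \emph{configuration} is an $N$-tuple $a=(a_j)$ of distinct points of $\Omega$, and $\sep(a)$ is the least of the numbers $1$, $|a_i-a_j|$ ($i\ne j$), $\dist(a_j,\partial\Omega)$.

We consider two settings. Either $\Omega$ is bounded, smooth and simply connected, and $u=g$ on $\partial\Omega$ for a smooth $g\colon\partial\Omega\to\So$ of degree $\sum d_j$. Or $\Omega=\R^2$, $\sum d_j=0$, and $u$ differs from a unit constant by an $H^1$ map. In both settings $E_\e$ is convex up to a quadratic term, so $H^1$ data produce a unique global solution $u_\e$, which satisfies the energy identity \cite{Bre} and is smooth for $t>0$. With the vorticity $J(u)=\frac1{2\pi}\curl(u\times\nabla u)$, we make the usual assumption
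\begin{align}\label{eq:H}
J(u_\e(0))\to\sum_jd_j\delta_{a_j^0}\ \text{ in }\mathcal D'(\Omega),\qquad E_\e(u_\e(0);\Omega)\le c_*L+M,
\end{align}
for a configuration $a^0$ and a constant $M\geq0$. Such data exist for every $a^0$ (Lemma~\ref{l:core}).

Let $\Omega_r=\Omega\setminus\bigcup\overline D_r(a_j)$. We denote by $\cX(a)$ the set of maps $u\in H^1_{loc}(\Omega\setminus\{a_j\};\So)$ of degree $d_j$ around $a_j$, with finite renormalized energy
\begin{align*}
\cE(u)=\limsup_{r\to0}\Big(E(u;\Omega_r)-c_*\ln\frac1r\Big),
\end{align*}
and with trace $g$ if $\Omega$ is bounded. The \emph{harmonic maps} $u\in\cH(a)$ are the elements of $\cX(a)$ which are smooth in $\Omega\setminus\{a_j\}$ and solve $iu\cdot\cL u=0$. Such a map exerts on $a_j$ the force
\begin{align*}
F_j(u)=-\int_{\partial D_r(a_j)}T(u)\nu,\qquad T(u)=(\nabla u)^\top S(\nabla u)-e(u)\Id,
\end{align*}
which does not depend on the small radius $r$. We write $F=(F_1,\dots,F_N)$.

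\begin{theorem}\label{t:main}
Let $0<\delta<1$ and let $u_\e$ solve \eqref{eq:flow}, \eqref{eq:H}. Along a subsequence of any sequence $\e\to0$, there are $T_*\in(0,\infty]$ and a curve of configurations $a\in H^1_{loc}([0,T_*))$, with $a(0)=a^0$, such that:
\begin{enumerate}
\item[(i)] $J(u_\e(t))\to\sum d_j\delta_{a_j(t)}$ for every $t<T_*$.
\item[(ii)] For a.e.\ $t<T_*$ the sequence $u_\e(t)$ is precompact in $H^1_{loc}(\Omega\setminus\{a_j(t)\})$, the set $\cH_t$ of its limit points is contained in $\cH(a(t))$, and
\begin{align}\label{eq:law}
\big(m_1\dot a_1(t),\dots,m_N\dot a_N(t)\big)\in\conv\{F(u):u\in\cH_t\}.
\end{align}
\item[(iii)] If $T_*<\infty$, then $\sep(a(t))\to0$ as $t\to T_*$. If $\Omega$ is bounded and all the $d_j$ are equal, then $T_*=\infty$.
\end{enumerate}
\end{theorem}

The law takes the form of an inclusion because the positions of the vortices no longer determine the harmonic map (Remark~\ref{r:nonuniq}). The next two theorems turn it into a closed differential equation, again for every $\delta$.

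In a bounded domain let $\cW(a)=\min_{\cX(a)}\cE$. We call $a^0$ \emph{regular} if there is $\eta>0$ such that $\cW$ is $C^{1,1}$ in $\{|a-a^0|<\eta\}$ and, for each $a$ in this ball, exactly one $u\in\cH(a)$ satisfies $\cE(u)<\cW(a)+\eta$, and for this map $F(u)=-\nabla\cW(a)$. Regular configurations form an open set.

\begin{theorem}\label{t:gf}
Let $0<\delta<1$ and let $\Omega$ be bounded.
\begin{enumerate}
\item[(i)] Any given configuration is regular for the boundary datum $e^{i\beta}g$, for a.e.\ $\beta\in\R$. For a.e.\ $\beta$, almost every configuration is regular.
\item[(ii)] Let $a^0$ be regular, and assume in addition to \eqref{eq:H} that $E_\e(u_\e(0);\Omega)\le c_*L+\gamma_*+\cW(a^0)+o(1)$, where $\gamma_*$ is the core energy of Lemma~\ref{l:core}. Then, with no need for a subsequence, the vortices follow the solution of
\begin{align}\label{eq:gf}
m_j\dot a_j=-\nabla_{a_j}\cW(a),\qquad a(0)=a^0,
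\end{align}
for as long as this solution stays regular.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:plane}
Let $0<\delta<1$ and $\Omega=\R^2$. The trajectories in Theorem~\ref{t:main} satisfy
\begin{align*}
\sum m_j\dot a_j=0,\qquad\sum m_j\,a_j\times\dot a_j=0,\qquad\frac d{dt}\sum m_j|a_j|^2=-2c_*,
\end{align*}
so a collision occurs in finite time. For a pair $a_\pm$ of degrees $\pm1$ no subsequence is needed, and
\begin{align*}
m_+\dot a_+=-m_-\dot a_-=-(c_++c_-)\frac{a_+-a_-}{|a_+-a_-|^2}.
\end{align*}
The two vortices meet at the point $\dfrac{m_+a_+^0+m_-a_-^0}{m_++m_-}$, at time $T_*=\dfrac{m_+m_-|a^0_+-a^0_-|^2}{2(m_++m_-)(c_++c_-)}$.
\end{theorem}

\begin{remark}\label{r:ratio}
The ratio of the speeds is $|\dot a_+|/|\dot a_-|=m_-/\pi$, and $m_-=\int_0^{2\pi}q\,d\psi-3\pi$. Since $q$ is not constant, the Cauchy-Schwarz inequality gives $\int q>4\pi$. Hence \emph{the positive vortex is strictly faster for every $\delta\neq0$}. As $\delta\to0$ we have $q=2-\frac34\delta\cos2\psi+O(\delta^2)$, and therefore $m_-/\pi=1+\frac9{32}\delta^2+o(\delta^2)$. As $\delta\to1$, $\kappa$ stays away from $0$ and $\int K^{-1/2}\to\infty$, so $m_-\to\infty$.
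\end{remark}

\begin{remark}\label{r:nonuniq}
Take the unit disk, $g=e^{i\theta}$, and one vortex at the origin. On suitable small circles a map of $\cX(0)$ is close to one of the fields $\pm ie^{i\theta}$ (Lemma~\ref{l:circle}). The symmetry $u\mapsto\overline{u(\bar x)}$ exchanges these two fields. So $\cE$ has at least two minimizers, however small $\delta>0$ is.
\end{remark}

\begin{remark}
At scale $\e$ the cores are entire solutions of the kind studied in \cite{KLS}. In degree $-1$ they are not known to be unique or nondegenerate, and the proof requires neither property. We do not treat the continuation of the flow after a collision, or vortices of higher degree.
\end{remark}

The proof of Theorem~\ref{t:main} has two parts. First, a calibration shows that at most times, and on average over the scales between $\e$ and $1$, each vortex is close to a homogeneous one. This gives the trajectories and the force. Here we use the bad disks of \cite{BBH,Str} (see \cite{GMS} for anisotropic critical points), the growing disks of \cite{Jer,San}, and the local conservation laws in the manner of \cite{JS}. The second part, which contains the main new idea, identifies the friction. The orientation of a negative vortex may vary with scale and time, and $\partial_tu_\e$ is only controlled in $L^2$. We show that a suitable combination of the momentum and of the energy flux is nevertheless, to leading order, the derivative of a bounded functional along the trajectory.

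Section~\ref{s:cal} contains the calibration, and Section~\ref{s:slow} the estimates at fixed time. The trajectories are constructed in Section~\ref{s:traj} and the friction is computed in Section~\ref{s:fric}. Theorem~\ref{t:gf} is proved in Section~\ref{s:gf}. Section~\ref{s:stress} collects the identities for the stress tensor and deduces Theorem~\ref{t:plane}.

\section{Homogeneous vortices and their calibration}\label{s:cal}

We use polar coordinates $(r,\theta)$ and the frame $(e_r,e_\theta)$ about a given center. Where $u\ne0$ we write $u=\rho v$, $v=e^{i\varphi}$ and $\psi=\varphi-\theta$, so that $\nabla u=\rho\,iv\otimes\nabla\varphi+v\otimes\nabla\rho$. Set
\begin{align*}
A=A(\varphi)=(1-\delta)\Id+2\delta\,iv\otimes iv,\qquad\text{so that}\qquad Ae_\theta=K(\psi)e_\theta-\delta\sin2\psi\,e_r .
\end{align*}
If $\rho=1$, then $e(u)=\frac12A\nabla\varphi\cdot\nabla\varphi$, and the equation $iu\cdot\cL u=0$ reads
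\begin{align}\label{eq:phase}
\dv(A(\varphi)\nabla\varphi)=\tfrac12A'(\varphi)\nabla\varphi\cdot\nabla\varphi .
\end{align}

Let $p=1-q<0$, and let $\Psi$ solve $\Psi'=-q(\Psi)$, $\Psi(0)=0$. The choice of $\kappa$ means that $\Psi(\theta+\frac\pi2)=\Psi(\theta)-\pi$. The \emph{homogeneous vortices} of degree $1$ and $-1$ are
\begin{align*}
\xi=\pm ie^{i\theta}\qquad\text{and}\qquad\xi=e^{i(\theta+\Psi(\theta-s))},\quad s\in\R .
\end{align*}
They go back to Dzyaloshinskii \cite{Dz}. Those of a given degree are related by the symmetries $u\mapsto\pm e^{-i\alpha}u(e^{i\alpha}x)$ of the energy. They satisfy
\begin{align}\label{eq:moments}
r\int_{\partial D_r}e(\xi)=c_\pm,\quad r\int_{\partial D_r}(\nabla\xi)^\top\nabla\xi=m_\pm\Id,\quad r\int_{\partial D_r}S(\nabla\xi)^\top\nabla\xi=c_\pm\Id .
\end{align}
This is immediate in degree $1$. In degree $-1$ the three integrands are $r^{-2}$ times $\frac12Kp^2$, $p^2e_\theta\otimes e_\theta$ and $p^2Ae_\theta\otimes e_\theta$. A $\pi$-periodic function of $\psi$ is $\frac\pi2$-periodic in $\theta$, hence orthogonal to $\cos2\theta$ and $\sin 2\theta$. It remains to use $d\theta=-d\psi/q$, where $\psi$ runs over an interval of length $4\pi$, and the fact that $p^2\sin2\psi/q$ is odd.

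We measure the distance to the homogeneous vortices by means of the matrices
\begin{align*}
P_+=\frac1r\,iv\otimes e_\theta,\qquad P_-=p(\psi)P_+,
\end{align*}
which depend only on $x$ and $u(x)$, and of the excess densities
\begin{align*}
\exc_+(u)=|\nabla u-P_+|^2+\frac{\cos^2\psi}{r^2}+\frac{W(u)}{\e^2},\qquad\exc_-(u)=|\nabla u-P_-|^2+\frac{W(u)}{\e^2}.
\end{align*}
In the two lemmas below, the condition that radii be at least $\e$ is void for $\So$-valued maps.

\begin{lemma}\label{l:annulus}
There are $C=C(\delta)$ and numbers $c(d)$, with $c(\pm1)=c_\pm$ and $c(\pm n)>nc_\pm$ for $n\ge2$, with the following property. Let $\cA=\{r_1<r<r_2\}$, $r_1\ge\e$, and let $u\in H^1(\cA)$ satisfy $\frac12\le|u|\le\frac32$ and have degree $d\ne0$, of sign $\pm$. Then
\begin{align*}
E_\e(u;\cA)\ge c(d)\ln\frac{r_2}{r_1}+\frac1C\int_\cA\exc_\pm(u)-C .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:annulus}]
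Let $d<0$ and $P=P_-$. We have $S(P):P=Kp^2/r^2$ and
\begin{align*}
S(P):\nabla u=\rho\,\frac pr\,Ae_\theta\cdot\nabla\varphi+2\delta\,\frac{p\cos\psi}r\,v\cdot\nabla\rho,
\end{align*}
where $Ae_\theta\cdot\nabla\varphi=K(1+\partial_\theta\psi)/r-\delta\sin2\psi\,\partial_r\psi$. Moreover $Kp-\frac12Kp^2=-\frac12K(q^2-1)=-\frac\kappa2$. Let $H$ be a primitive of $-\delta p\sin2\psi$. It is $\pi$-periodic, because $p$ is even and $\pi$-periodic. Expanding the square, we find
\begin{align}\label{eq:cal}
\frac12S(\nabla u):\nabla u&=\frac12S(\nabla u-P):(\nabla u-P)+\frac{Kp\,\partial_\theta\psi-\kappa/2}{r^2}+\frac{\partial_r[H(\psi)]}r+R,\\
R&=(\rho-1)\frac prAe_\theta\cdot\nabla\varphi+2\delta\,\frac{p\cos\psi}r\,v\cdot\nabla(\rho-1).\nonumber
\end{align}
The term containing $H$ integrates to bounded boundary terms. The term before it integrates to $c(d)\ln(r_2/r_1)$, where
\begin{align*}
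c(d)=(1-d)I_0-\pi\kappa,\qquad I_0=\int_0^{2\pi}K|p|\,d\psi .
\end{align*}
Taking $u=\xi$ shows that $c(-1)=c_-$. Since $\kappa=K|p|(|p|+2)>2K|p|$, we have $\pi\kappa>I_0$, that is, $I_0>c_-$. So $c(-n)=c_-+(n-1)I_0>nc_-$ for $n\ge2$.

We integrate the second term of $R$ by parts. As $|\nabla u|\le|\nabla u-P|+C/r$ and $|\rho-1|\le1$,
\begin{align*}
\Big|\int_\cA R\Big|&\le C+C\int_\cA|\rho-1|\Big(\frac{|\nabla u|}r+\frac1{r^2}\Big)\\
&\le C+\frac{1-\delta}4\int_\cA|\nabla u-P|^2+C\int_\cA\frac{|\rho-1|}{r^2}.
\end{align*}
Finally $C|\rho-1|r^{-2}\le\frac12\e^{-2}W(u)+C'\e^2r^{-4}$, and the integral of $\e^2r^{-4}$ over $\{r\ge\e\}$ is $\pi$.

For $d>0$ we use instead
\begin{align*}
\frac12S(\nabla u):\nabla u=\frac{1-\delta}2\Big(|\nabla u-P_+|^2+\frac{2\rho\,\partial_\theta\varphi-1}{r^2}\Big)+\delta(\dv u)^2
\end{align*}
and $\tr P_+=\cos\psi/r$. Replacing $\rho$ by $1$ creates an error of the same type as $R$, and we obtain the claim with $c(d)=(2d-1)c_+$.
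\end{proof}

\begin{remark}
Identity \eqref{eq:cal} is Weierstrass' formula for the field formed by the rotations of $\xi$. The corresponding Jacobi field was used by Contreras and Lamy \cite{CL} to prove linear stability. For $\rho=1$, \eqref{eq:cal} shows that $\xi$ is minimizing in every annulus. This disagrees with the case $d=-1$ of the third item of Theorem~1.1 in the preprint \cite{CL}. We use no result of that paper, and \eqref{eq:cal} is a pointwise identity whose verification is given in full above.
\end{remark}

We record the exact formulas for $\So$-valued maps. In degree $-1$ we can write $\psi=\Psi(\theta-h)$ with $h$ single-valued, and then $\nabla\varphi=pe_\theta/r+q\nabla h$. In degrees $-1$ and $1$ respectively,
\begin{align}
e(u)&=\frac{q^2}2A\nabla h\cdot\nabla h+\frac{Kp\,\partial_\theta\psi-\kappa/2}{r^2}+\frac{\partial_r[H(\psi)]}r,\label{eq:exact-}\\
e(u)&=\frac12A\nabla\psi\cdot\nabla\psi+\delta\frac{\cos^2\psi}{r^2}+\frac{K\partial_\theta\psi+(1-\delta)/2}{r^2}+\frac{\partial_r[\delta\cos^2\psi]}r.\label{eq:exact+}
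\end{align}
Thus $\cE(u)$ is finite exactly when the excess is integrable near each $a_j$. In that case, by the trace inequality on dyadic annuli, $h(r,\cdot)$ minus its mean, respectively $\cos\psi(r,\cdot)$, tends to $0$ in $L^2(d\theta)$ as $r\to0$. So $\int H(\psi)\,d\theta$, respectively $\int\cos^2\psi\,d\theta$, tends to a constant independent of $u$, and the $\limsup$ defining $\cE$ is a limit.

\begin{lemma}\label{l:circle}
Let $r\ge\e$, let $\frac12\le|u|\le\frac32$ on $\partial D_r$ with degree $\pm1$, and set $\tau^2=r\int_{\partial D_r}\exc_\pm(u)$. There is a homogeneous vortex $\xi$ of the same degree such that
\begin{align*}
\sup_{\partial D_r}|u-\xi|^2+r\int_{\partial D_r}|\nabla u-\nabla\xi|^2\le C\tau^2 .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:circle}]
We have $\|\rho-1\|_{H^1(d\theta)}\le C\tau$. In degree $-1$, the function $\partial_\theta h=(\partial_\theta\varphi-p)/q$ is $O(\tau)$ in $L^2(d\theta)$, so $h$ is uniformly within $C\tau$ of a constant. In degree $1$, both $\partial_\theta\psi$ and $\cos\psi$ are $O(\tau)$ in $L^2(d\theta)$, so $\psi$ is uniformly within $C\tau$ of a point of $\frac\pi2+\pi\Z$. This bounds $|u-\xi|$. The gradient bound follows, since $rP_\pm$ is Lipschitz in $u$ and $\nabla\xi=P_\pm$ for $u=\xi$.
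\end{proof}

As a consequence, let $u$ be as in Lemma~\ref{l:annulus}, with $d=\pm1$, $r_2\le1$ and $\int_\cA\exc_\pm(u)\le C$. For a radial weight $0\le\omega\le1$ supported in $\overline\cA$, \eqref{eq:moments} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:avg}
\begin{aligned}
\int\omega\,(\nabla u)^\top\nabla u&=m_\pm\Id\int\omega\,\frac{dr}r+O(\sqrt L),\\
\int\omega\,S(\nabla u)^\top\nabla u&=c_\pm\Id\int\omega\,\frac{dr}r+O(\sqrt L).
\end{aligned}
\end{equation}

\section{The vortex structure of slowly moving maps}\label{s:slow}

We call a sequence of smooth maps $u_\e$, satisfying the boundary condition, \emph{slow} if
\begin{align*}
E_\e(u_\e;\Omega)\le c_*L+M,\qquad\|f_\e\|_{L^2(\Omega)}\le L^2,\quad\text{where }f_\e=\cL u_\e-\e^{-2}\nabla W(u_\e).
\end{align*}
We set $\mu_\e=e_\e(u_\e)/L$ and $T_\e=(\nabla u_\e)^\top S(\nabla u_\e)-e_\e(u_\e)\Id$. In this section constants depend only on $\delta,N,M$ unless otherwise indicated. In particular they do not depend on the subsequences that we extract.

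\begin{lemma}\label{l:bad}
There is $\eta_0>0$ such that, along a subsequence of any slow sequence, $\mu_\e\rightharpoonup\mu$ as measures and $J(u_\e)\to\sum_{z\in Z}n_z\delta_z$. Here $Z\subset\Omega$ is finite, $n_z\in\Z$, and $\mu(\{z\})\ge\eta_0/2$ for $z\in Z$. Moreover $|u_\e|\to1$ locally uniformly in $\Omega\setminus\operatorname{supp}\mu$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:bad}]
All points below lie in a fixed compact subset of $\Omega$, and $\e$ is small. The map $\tilde u(y)=u_\e(x+\e y)$ satisfies $\|\cL\tilde u-\nabla W(\tilde u)\|_{L^2(D_4)}\le\e L^2\le1$. Test this equation with $\chi^4\tilde u$, for a cut-off $\chi$. The gradient term and the quartic term absorb the others, so $\|\tilde u\|_{H^1(D_3)}\le C$. Elliptic estimates then give
\begin{align}\label{eq:H2}
\|\tilde u\|_{H^2(D_2)}+\|\tilde u\|_{C^{1/2}(D_2)}\le C .
\end{align}
Hence $||u_\e(x)|-1|\ge\nu>0$ implies $\int_{D_\e(x)}\e^{-2}W(u_\e)\ge C(\nu)^{-1}$. For a disk $D$ of radius $r\le\e^{1/4}$, the Pohozaev identity \eqref{eq:poho} gives
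\begin{align}\label{eq:pohoineq}
\int_D\e^{-2}W(u_\e)\le Cr\int_{\partial D}e_\e(u_\e)+C\e^{1/4}L^{5/2}.
\end{align}
So for such a point $x$,
\begin{align}\label{eq:eta}
r\int_{\partial D}e_\e(u_\e)\ge\eta(\nu)>0\qquad\text{if }D\supset D_\e(x)\text{ has radius }r\le\e^{1/4}.
\end{align}
In particular $\mu_\e(D_{\sqrt\e}(x))\ge\eta(\nu)/2$, which proves the last assertion.

Take $\nu=\frac12$, $\eta_0=\eta(\frac12)$, and call such points \emph{bad}. A maximal $2\sqrt\e$-separated set of bad points has at most $C$ elements. Around each of them there is a circle of radius $r\in(3\sqrt\e,\e^{1/4})$ with $r\int e_\e\le C$. By \eqref{eq:pohoineq}, the potential energy within distance $\e$ of the bad points is at most $C$. Choosing now a maximal $2\e$-separated set, we cover the bad points by at most $N_0$ disks of radius $2\e$ centered at bad points, where $N_0$ does not depend on the compact set. Along a diagonal subsequence the centers converge, and $Z$ is the set of their limits.

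Let $\hat u_\e=u_\e/\max(|u_\e|,\frac12)$. Then $|u_\e\times\nabla u_\e-\hat u_\e\times\nabla\hat u_\e|\le C|1-|u_\e|^2||\nabla u_\e|$, which tends to $0$ in $L^1$. The function $J(\hat u_\e)=\pi^{-1}\det\nabla\hat u_\e$ is supported in the above disks, and is bounded in $L^1$ by \eqref{eq:H2}. Its integral near $z$ is the degree of $u_\e$ around $z$. This gives the limit of $J(u_\e)$.
\end{proof}

\begin{proposition}\label{p:structure}
In Lemma~\ref{l:bad}, assume that there are disjoint sets $B_1,\dots,B_N$ with $\sum_{z\in B_j}n_z=d_j$. Then $Z=\{a_1,\dots,a_N\}$ with $a_j\in B_j$ and $n_{a_j}=d_j$, and $\mu=\sum c_j\delta_{a_j}$. Let $4\sigma\le\sep(a)$. For fixed $r\le\sigma$ and small $\e$,
\begin{align}\label{eq:lower}
E_\e(u_\e;D_r(a_j))\ge c_j\ln\frac r\e-C,\qquad E_\e(u_\e;\Omega_r)\le c_*\ln\frac1r+C .
\end{align}
There are also points $x_j^\e\to a_j$ and a constant $C_\sigma$ such that, for small $\e$,
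\begin{align}\label{eq:excess}
\frac12\le|u_\e|\le\frac32\ \text{ in }\cA_j=\{C_\sigma\e<|x-x_j^\e|<\sigma\},\qquad\int_{\cA_j}\exc_{d_j}(u_\e)\le C_\sigma,
\end{align}
the excess being computed about $x_j^\e$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:structure}]
Let $z\in Z$, with $n_z\ne0$ of sign $\pm$, and let $\overline D_r(z)\subset\Omega$ contain no other point of $Z$. We start from the disks of radius $2\e$ near $z$ and let them grow as in \cite{Jer,San}. Whenever two closed disks meet, they are replaced by one disk that contains them and whose radius is the sum of their radii. Between these events the centers are fixed and all radii grow like $e^s$. We stop when the sum of the radii is $r/3$, which happens at $s=\ln(r/\e)+O(1)$.

The disks stay in $D_r(z)$ and sweep out at most $N_0^2$ disjoint annuli, free of bad points. For each $s$ some disk has a degree of the sign of $n_z$. We apply Lemma~\ref{l:annulus} to the annuli of nonzero degree. To the others we apply \eqref{eq:eta}, which is available for $s\le L/2$. Let $s_z$ be the minimum of $L/2$ and of the first $s$ at which one disk is left. With $\eta_1=\min(\eta_0,c_+,c_-)$ we obtain
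\begin{align}\label{eq:growth}
E_\e(u_\e;D_r(z))\ge c_\pm\ln\frac r\e+\eta_1s_z-C .
\end{align}

Each $B_j$ contains a point $a_j\in Z$ whose degree has the sign of $d_j$, and $\mu(\{a_j\})\ge c_j$ by \eqref{eq:growth}. Since $\mu(\Omega)\le c_*$, this exhausts $\mu$, and hence $Z$. Now \eqref{eq:growth} and the upper bound on the energy give \eqref{eq:lower}, and also $s_{a_j}\le C_\sigma$. So the bad points near $a_j$ lie in a single disk $D_{C_\sigma\e}(x_j^\e)$. Subtracting the energy of the other vortices gives $E_\e(u_\e;\cA_j)\le c_jL+C_\sigma$, and Lemma~\ref{l:annulus} yields \eqref{eq:excess}.
\end{proof}

\begin{proposition}\label{p:limit}
In Proposition~\ref{p:structure}, a subsequence of $u_\e$ converges weakly in $H^1_{loc}(\overline\Omega\setminus Z)$ to a map $u\in\cX(a)$ with $\cE(u)\le C$. If $\|f_\e\|_{L^2}\to0$, then $u\in\cH(a)$, the convergence is strong in $H^1_{loc}(\Omega\setminus Z)$, and $T_\e\to T(u)$ in $L^1_{loc}(\Omega\setminus Z)$.
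\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:limit}]
The first claim follows from \eqref{eq:lower}; the degrees pass to the limit because $u_\e\times\nabla u_\e$ converges weakly away from $Z$. Assume that $\|f_\e\|_{L^2}\to0$. In a disk $D\Subset\Omega\setminus Z$ write $u_\e=\rho v$ with $v=e^{i\varphi_\e}$. Then $\rho\to1$ uniformly, and we may assume that $\varphi_\e\rightharpoonup\varphi$ in $H^1(D)$.

We first rule out concentration of energy. For constants $\Lambda\ge1$ and $k$, set $w=\Lambda(\varphi_\e-k)$ and
\begin{align*}
Y=\sinh(w)\,iu_\e+\Lambda\cosh(w)(\rho-1)v .
\end{align*}
Then $\nabla W(u_\e)\cdot Y\ge0$ and
\begin{align*}
|\nabla Y-\Lambda\cosh(w)\nabla u_\e|\le C(1+\Lambda^2|\rho-1|)\cosh(w)|\nabla u_\e| .
\end{align*}
Fix $\Lambda$ so large that $S(\nabla u_\e):\nabla Y\ge|\nabla u_\e|^2$ for small $\e$. Let $D_{2r}(x)\subset D$, and let $\chi$ be a standard cut-off between $D_r(x)$ and $D_{2r}(x)$. Testing the equation with $\chi^2Y$ gives
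\begin{align*}
\int\chi^2|\nabla u_\e|^2\le C\int|\nabla\chi|^2|Y|^2+C\int\chi^2|f_\e||Y| .
\end{align*}
By Trudinger's inequality, $\cosh w$ is bounded in every $L^s(D)$, $s<\infty$. Therefore
\begin{align*}
\limsup_{\e\to0}\int_{D_r(x)}|\nabla u_\e|^2\le\frac C{r^2}\int_{D_{2r}(x)}\sinh^2\big(\Lambda(\varphi-k)\big).
\end{align*}
Let $k$ be the mean of $\varphi$ on $D_{2r}(x)$. By the scale-invariant form of Trudinger's inequality, the right-hand side tends to $0$ with $\|\nabla\varphi\|_{L^2(D_{2r}(x))}$, hence as $r\to0$.

Next we test the equation with $\sum_l\partial_l(\chi^2\partial_lu_\e)$. We have $D^2W(u)\ge-|1-|u|^2|\,\Id$, and the equation itself gives $\e^{-2}|1-|u_\e|^2|\le C(|D^2u_\e|+|f_\e|)$. Hence
\begin{align*}
\int\chi^2|D^2u_\e|^2\le C\int\big(\chi^2|\nabla u_\e|^4+|\nabla\chi|^2|\nabla u_\e|^2+|f_\e|^2\big).
\end{align*}
The embedding $W^{1,1}\subset L^2$, applied to $\chi|\nabla u_\e|^2$, gives
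\begin{align*}
\int\chi^2|\nabla u_\e|^4\le C\int_{\operatorname{supp}\chi}|\nabla u_\e|^2\ \int\big(\chi^2|D^2u_\e|^2+|\nabla\chi|^2|\nabla u_\e|^2\big).
\end{align*}
For small $r$ the quartic term can thus be absorbed. So $u_\e$ is bounded in $H^2_{loc}(\Omega\setminus Z)$, and $\e^{-2}(1-|u_\e|^2)$ is bounded in $L^2_{loc}$. This gives both convergences and $iu\cdot\cL u=0$. An $H^2_{loc}$ solution of \eqref{eq:phase} is smooth by the usual bootstrap.
\end{proof}

\section{Existence of vortex trajectories}\label{s:traj}

From now on $u_\e$ solves \eqref{eq:flow}, \eqref{eq:H}, so that $f_\e=\partial_tu_\e/L$. We introduce the speed, the momentum and the energy flux
\begin{align*}
V_\e(t)=\frac{\|\partial_tu_\e(t)\|_{L^2}}{\sqrt L},\qquad\Pi_\e=\frac{(\nabla u_\e)^\top\partial_tu_\e}L,\qquad\Theta_\e=\frac{S(\nabla u_\e)^\top\partial_tu_\e}L .
\end{align*}
The energy lost between the times $s$ and $t$ is $\int_s^tV_\e^2$, and $\|\Pi_\e(t)\|_{L^1}+\|\Theta_\e(t)\|_{L^1}\le CV_\e(t)$. By a direct computation and by \eqref{eq:divT},
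\begin{align}\label{eq:cons}
\partial_t\mu_\e=\dv\Theta_\e-L^{-2}|\partial_tu_\e|^2,\qquad\dv T_\e=\Pi_\e .
\end{align}

Call a time $t>0$ \emph{good} if $\|\partial_tu_\e(t)\|_{L^2}\le L^3$. Along any sequence of good times, $u_\e$ is slow. Since $\int_0^\infty V_\e^2\le CL$, the other times have total measure less than $\ell_\e=CL^{-4}$. The identity $u\times\nabla u-w\times\nabla w=(u-w)\times\nabla(u+w)-\nabla(u\times w)$ shows that for a test function $\chi$,
\begin{align}\label{eq:Jcont}
\big|\langle J(u_\e(t))-J(u_\e(s)),\chi\rangle\big|\le C_\chi\sqrt L\,\|u_\e(t)-u_\e(s)\|_{L^2}\le C_\chi L^{3/2}|t-s|^{1/2}.
\end{align}
This is $o(1)$ when $|t-s|\le\ell_\e$.

\begin{proposition}\label{p:traj}
Assume that $J(u_\e(t_0))\to\sum d_j\delta_{\bar a_j}$, with $\sep(\bar a)\ge8\sigma$. Let $0\le\chi_j\le1$ be a cut-off equal to $1$ on $D_{2\sigma}(\bar a_j)$ and supported in $D_{3\sigma}(\bar a_j)$. There is $\tau=\tau(\delta,N,M,\sigma)>0$ such that, on $I=[t_0,t_0+\tau]$ and along a subsequence, the following holds.
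\begin{enumerate}
\item[(i)] $V_\e$ is bounded in $L^2(I)$.
\item[(ii)] There are curves $a_j\in H^1(I;D_{\sigma/8}(\bar a_j))$ such that $J(u_\e(t))\to\sum d_j\delta_{a_j(t)}$ for all $t\in I$, and $\int\chi_j\Theta_\e\,dx\rightharpoonup-c_j\dot a_j$ in $L^2(I)$.
\item[(iii)] For small $\e$, \eqref{eq:lower} and \eqref{eq:excess} hold at all good times $t\in I$, and $x_j^\e(t)-a_j(t)\to0$ uniformly over these times.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:traj}]
Choose a good time $s_\e\in[t_0,t_0+\ell_\e]$. By \eqref{eq:Jcont}, Proposition~\ref{p:structure} applies to $u_\e(s_\e)$, with $a=\bar a$. Let $C_0=C_0(\sigma)\geq 0$ be such that \eqref{eq:lower}, with $r=\sigma$, implies $E_\e\ge c_*L-C_0$. Let $t_\e$ be the last time in $I$ at which $E_\e\ge c_*L-C_0-1$. Then $t_\e\ge s_\e$, and on $I_\e=[s_\e,t_\e+\ell_\e]$,
\begin{align*}
\int_{I_\e}V_\e\le\sqrt{\tau(M+C_0+1)}+o(1).
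\end{align*}
Test the first identity in \eqref{eq:cons} with $\zeta=\min(\sigma,\dist(x,\{\bar a_j\}))$. This is legitimate by the energy identity, since $\sigma-\zeta$ has compact support. If $\tau$ is small enough in terms of $\sigma$, then for small $\e$,
\begin{align*}
\int\zeta\mu_\e(t)\le\int\zeta\mu_\e(s_\e)+C\int_{I_\e}V_\e\le\frac{\eta_0\sigma}{32}\qquad\text{for all }t\in I_\e .
\end{align*}
So along any sequence of good times in $I_\e$, the set $Z$ of Lemma~\ref{l:bad} lies in $\bigcup\overline D_{\sigma/16}(\bar a_j)$.

It follows that $\langle J(u_\e(t)),\chi_j\rangle$ is within $o(1)$ of an integer, uniformly for good $t\in I_\e$. By \eqref{eq:Jcont} this holds for all $t\in I_\e$, and by continuity in $t$ the integer is $d_j$. Hence Proposition~\ref{p:structure} applies along any sequence of good times in $I_\e$, with $B_j=D_\sigma(\bar a_j)$. If we had $t_\e<t_0+\tau$ along a subsequence, a good time in $[t_\e,t_\e+\ell_\e]$ would contradict the choice of $C_0$. Thus $t_\e=t_0+\tau$ for small $\e$, which proves (i).

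Let $y_j^\e(t)=c_j^{-1}\int x\chi_j\mu_\e(t)$. By \eqref{eq:cons},
\begin{align*}
c_j\dot y_j^\e+\int\chi_j\Theta_\e=-\int x\,(\nabla\chi_j\cdot\Theta_\e)+O(V_\e^2/L).
\end{align*}
The integral on the right is $O(V_\e/\sqrt L)$ at good times, by \eqref{eq:lower}, and $O(V_\e)$ at all times. So the right-hand side tends to $0$ in $L^1(I)$, while $\int\chi_j\Theta_\e$ is bounded in $L^2(I)$. Along a subsequence, $y_j^\e$ converges uniformly to a curve $a_j\in H^1(I)$, and $\int\chi_j\Theta_\e\rightharpoonup-c_j\dot a_j$. For any sequence of good times tending to $t$, the points given by Proposition~\ref{p:structure} must be the $a_j(t)$. With \eqref{eq:Jcont} this gives (ii). Applied to a sequence of times at which (iii) would fail, it gives (iii).
\end{proof}

\section{The friction coefficients are $m_+$ and $m_-$}\label{s:fric}

\begin{proposition}\label{p:fric}
In Proposition~\ref{p:traj} we have $\int\chi_j\Pi_\e\,dx\rightharpoonup-m_j\dot a_j$ in $L^2(I)$.
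\end{proposition}

Before proving this, we deduce the motion law.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We apply Proposition~\ref{p:traj} repeatedly, starting at $t_0=0$ and taking $8\sigma=\sep(a(t_0))$ each time. A diagonal subsequence gives $a$ on an interval $[0,T_*)$, and (i). If $T_*<\infty$, the successive values of $\tau$ tend to $0$, hence so do those of $\sigma$, and $\sep(a(t))\to0$.

Consider one of these intervals $I$, and let $F_j^\e=\int T_\e\nabla\chi_j\,dx$. By \eqref{eq:cons} and Proposition~\ref{p:fric},
\begin{align*}
F_j^\e=-\int\chi_j\Pi_\e\rightharpoonup m_j\dot a_j\qquad\text{in }L^2(I).
\end{align*}
Since $\int_I\|f_\e\|_{L^2}^2\le C_\sigma/L$, we may assume that $\|f_\e(t)\|_{L^2}\to0$ for a.e.\ $t$. For such $t$, Proposition~\ref{p:limit} shows that $u_\e(t)$ is precompact and that $\cH_t\subset\cH(a(t))$. It also shows that $F^\e(t)$ is bounded, and that its limit points form the set $F(\cH_t)$, which is therefore compact. By Mazur's lemma, convex combinations of tails of the sequence $F^\e$ converge a.e.\ to its weak limit. This proves \eqref{eq:law}.

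Finally let $\Omega$ be bounded and all the $d_j$ equal. By Proposition~\ref{p:limit} it suffices to show that $u\in\cX(a)$ and $\cE(u)\le C$ imply a lower bound on $\sep(a)$. Extend $u$ by a fixed smooth $\So$-valued map to a neighborhood of $\overline\Omega$. Let the disks $D_r(a_j)$ grow, as in Proposition~\ref{p:structure}, up to a fixed small total radius. After the first merging, the sum of the numbers $c(d)$ exceeds $c_*$ by a fixed $\eta>0$. Letting $r\to0$, we get $\cE(u)\ge-\eta\ln\min_{i\ne j}|a_i-a_j|-C$. So the vortices stay apart, and Lemma~\ref{l:annulus} then bounds the excess in disks of fixed radius around the $a_j$. Since $|P_\pm|\ge1/(Cr)$ and the extension is Lipschitz, the part of this excess outside $\Omega$ is at least $-C^{-1}\ln\dist(a_j,\partial\Omega)-C$. So the vortices also stay away from $\partial\Omega$.
\end{proof}

To prove Proposition~\ref{p:fric} we need to follow a core with a precision close to $\e$, along a curve whose velocity is under control. In the rest of this section constants may depend on $\sigma$, but not on $\eta$.

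\begin{lemma}\label{l:track}
Fix $j$ and $\eta\in(0,1)$, and let $\lambda=\e^{1-\eta}$. For small $\e$ there is $b_\e\in H^1(I;\R^2)$ such that $|\dot b_\e|\le C\eta^{-1}V_\e$ a.e., and $|b_\e-x_j^\e|\le\lambda/2$ at all good times. In particular $\dot b_\e\rightharpoonup\dot a_j$ in $L^2(I)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:track}]
Let $s,t\in I$ be good, and suppose that $\ell=|x_j^\e(s)-x_j^\e(t)|\ge\lambda/4$. Note that $\ell\le\sigma/2$. Set $\zeta=(\ell/2-|x-x_j^\e(s)|)_+$. Lemma~\ref{l:annulus}, applied between the radii $C\e$ and $\ell/4$, gives
\begin{align*}
\int\zeta\mu_\e(s)\ge\frac\ell4\big(c_j\eta-o(1)\big).
\end{align*}
The support of $\zeta$ lies in $\{\ell/2\le|x-x_j^\e(t)|\le3\ell/2\}$, so $\int\zeta\mu_\e(t)\le C\ell/L$ by \eqref{eq:excess}. By \eqref{eq:cons} the two integrals differ by at most $C|\int_s^tV_\e|+C\ell/L$. Hence, for all good $s,t$,
\begin{align*}
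|x_j^\e(s)-x_j^\e(t)|\le\frac\lambda4+\frac C\eta\Big|\int_s^tV_\e\Big| .
\end{align*}
Define the two components of $b_\e$ by
\begin{align*}
b_{\e,k}(t)=\inf_{s\in I\text{ good}}\Big(x_{j,k}^\e(s)+\frac C\eta\Big|\int_s^tV_\e\Big|\Big),\qquad k=1,2 .
\end{align*}
Then $|\dot b_{\e,k}|\le C\eta^{-1}V_\e$, and $x^\e_{j,k}-\lambda/4\le b_{\e,k}\le x^\e_{j,k}$ at good times.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fric}]
All the quantities below are bounded in $L^2(I)$, so the times that are not good do not contribute to their weak limits.

If $d_j=1$, then $\int\chi_j(\dv u_\e)^2\le C$ at good times, by \eqref{eq:H2}, \eqref{eq:lower} and \eqref{eq:excess}. Therefore
\begin{align*}
\int\chi_j\big(\Theta_\e-(1-\delta)\Pi_\e\big)=\frac{2\delta}L\int\chi_j(\dv u_\e)\partial_tu_\e=O(V_\e/\sqrt L),
\end{align*}
and the claim follows from $c_+=(1-\delta)m_+$.

Let $d_j=-1$. Set
\begin{align*}
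\alpha=\int_0^{2\pi}p\,d\psi\Big/\int_0^{2\pi}Kp\,d\psi,
\end{align*}
so that $p(1-\alpha K)$ has a \emph{periodic} primitive $G$. For $P=P_-$ and any vector $w$,
\begin{align}\label{eq:exactform}
(P-\alpha S(P))^\top w=\frac{iv\cdot w}r\big(G'(\psi)e_\theta-\alpha H'(\psi)e_r\big)-2\alpha\delta\,\frac{v\cdot w}r\,p\cos\psi\;v .
\end{align}
On the unit circle of the target, this is the differential of a single-valued function of $u$. To exploit this, fix $\eta$ and take $\lambda$, $b_\e$ from Lemma~\ref{l:track}. Let $0\le\omega(r)\le1$ be a cut-off equal to $1$ on $[2\lambda,\sigma/4]$ and supported in $[\lambda,\sigma/2]$. Let $\zeta\in C_c^\infty(0,\infty)$ equal $1$ near $[\frac12,\frac32]$. For $y=re^{i\theta}$ and $u=\rho v$, define
\begin{align*}
\Gamma(y,u)=\frac{\omega(r)\zeta(\rho)}r\Big(G(\psi)e_\theta-\alpha H(\psi)e_r-2\alpha\delta(\rho-1)\,p(\psi)\cos\psi\;v\Big).
\end{align*}
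This is a smooth function on $\R^2\times\R^2$, with $|\Gamma|+|D_u\Gamma|\le C\omega/r$. Hence
\begin{align*}
\Phi_\e(t)=\int\Gamma\big(y,u_\e(t,b_\e(t)+y)\big)\,dy
\end{align*}
is bounded uniformly in $t$ and $\e$, and $\dot\Phi_\e/L\to0$ in distributions. On the other hand,
\begin{align*}
\frac{\dot\Phi_\e}L=\frac1L\int D_u\Gamma\,\big(\partial_tu_\e+\nabla u_\e\,\dot b_\e\big)\,dy,
\end{align*}
which is $O(V_\e+|\dot b_\e|)$ at a.e.\ time.

Let $t$ be good. Moving the center from $x_j^\e(t)$ to $b_\e(t)$ changes $P$ by $O(\lambda/r^2)$ in $\{r\ge\lambda\}$. So the excess about $b_\e(t)$ has a bounded integral over the support of $\omega$. By \eqref{eq:exactform}, $D_u\Gamma=\omega(P-\alpha S(P))^\top+O(\omega|\rho-1|/r)$. Hence
\begin{align*}
\big\|D_u\Gamma-\omega\,(\nabla u_\e-\alpha S(\nabla u_\e))^\top\big\|_{L^2}\le C .
\end{align*}
Using \eqref{eq:avg} and $\int\omega\,dr/r=(1-\eta)L+O(1)$, we find
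\begin{align*}
\frac{\dot\Phi_\e}L=\int\omega\,(\Pi_\e-\alpha\Theta_\e)+(1-\eta)(m_--\alpha c_-)\dot b_\e+O\Big(\frac{V_\e+|\dot b_\e|}{\sqrt L}\Big).
\end{align*}
By \eqref{eq:H2}, \eqref{eq:lower} and \eqref{eq:excess}, the energy in the region where $\omega\ne\chi_j$ is at most $C(\eta L+1)$. So replacing $\omega$ by $\chi_j$ in the integral costs at most $C\sqrt\eta\,V_\e$, for small $\e$.

Let $\Pi_*$ be a weak limit point of $\int\chi_j\Pi_\e$. Letting $\e\to0$ and using Proposition~\ref{p:traj}, we obtain
\begin{align*}
\big\|\Pi_*+\alpha c_-\dot a_j+(1-\eta)(m_--\alpha c_-)\dot a_j\big\|_{L^2(I)}\le C\sqrt\eta .
\end{align*}
As $\eta\to0$ this becomes $\Pi_*=-m_-\dot a_j$.
\end{proof}

\section{The motion is a gradient flow for generic boundary data}\label{s:gf}

\begin{proof}[Proof of Theorem~\ref{t:gf}]
By Lemmas~\ref{l:generic} and \ref{l:branch} below, for every $a^0$ and a.e.\ $\beta$, the pair $(a^0,\beta)$ is interior to the set of $(a,\beta)$ such that $a$ is regular for $e^{i\beta}g$. Fubini's theorem, applied to this interior, completes the proof of (i).

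We turn to (ii). On each interval $I$ of Proposition~\ref{p:traj}, expanding $\chi_j|\partial_tu_\e+\nabla u_\e\,\dot a_j|^2\ge0$ gives
\begin{align*}
V_\e^2\ge\sum_j\Big(-2\dot a_j\cdot\int\chi_j\Pi_\e-\frac1L\int\chi_j|\nabla u_\e\,\dot a_j|^2\Big).
\end{align*}
By Proposition~\ref{p:fric} and \eqref{eq:avg}, it follows that $\liminf\int_0^tV_\e^2\ge\int_0^t\sum m_j|\dot a_j|^2$, the analogue of the velocity bound in \cite{SS}. With the energy identity and Lemma~\ref{l:core}, we get for a.e.\ $t<T_*$
\begin{align}\label{eq:EDI}
\cE(u)\le\cW(a^0)-\int_0^t\sum_jm_j|\dot a_j|^2\qquad\text{for all }u\in\cH_t .
\end{align}
Suppose that $a$ coincides with the solution of \eqref{eq:gf} up to a time $t_1\ge0$ at which this solution is still regular. Then $t_1<T_*$, and for $t\ge t_1$ the right-hand side of \eqref{eq:EDI} is at most $\cW(a(t_1))$. For $t$ close to $t_1$ this is less than $\cW(a(t))+\eta$, where $\eta$ comes from the regularity of $a(t_1)$. So $\cH_t$ consists of one map, with force $-\nabla\cW(a(t))$, and \eqref{eq:law} reduces to \eqref{eq:gf}. Since $\nabla\cW$ is locally Lipschitz, the two curves coincide beyond $t_1$. The limit being unique, no subsequence is needed.
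\end{proof}

It remains to prove the lemmas. The first one, which also holds in the plane, follows the scheme of \cite{BBH}.

\begin{lemma}\label{l:core}
There are real numbers $\gamma_\pm=\gamma_\pm(\delta)$ such that, with $\gamma_*=\sum\gamma_{d_j}$, the following holds. In Proposition~\ref{p:limit},
\begin{align*}
\liminf_{\e\to0}\big(E_\e(u_\e;\Omega)-c_*L\big)\ge\gamma_*+\cE(u).
\end{align*}
Conversely, for each $u\in\cX(a^0)$, constant near infinity if $\Omega=\R^2$, there are initial data satisfying \eqref{eq:H} with energy $c_*L+\gamma_*+\cE(u)+o(1)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:core}]
Let $\xi$ be a homogeneous vortex of degree $\pm1$. The quantity
\begin{align*}
\min\{E_1(w;D_R):w=\xi\text{ on }\partial D_R\}-c_\pm\ln R
\end{align*}
does not depend on the choice of $\xi$. It is nonincreasing in $R$, since $w$ can be extended by $\xi$. Let $\gamma_\pm\ge-\infty$ be its limit as $R\to\infty$. On a circle where Lemma~\ref{l:circle} applies with $\tau$ small, we can join the map to a homogeneous vortex across an annulus of ratio $2$, by interpolating modulus and phase linearly in $\ln r$. This costs at most $c_\pm\ln2+C\tau$.

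Given $u\in\cX(a^0)$, choose $r\in[\e^{1/2},\e^{1/4}]$ such that $\tau^2\le C/L$ on all the circles $\partial D_r(a^0_j)$. Interpolate in $D_r\setminus D_{r/2}$, and insert a rescaled minimizer $w$ in $D_{r/2}$. The modified region contributes $O(r\sqrt L)$ to the $L^1$ norm of $u\times\nabla u$, so the vorticity has the required limit. Also $\limsup(E_\e-c_*L)\le\gamma_*+\cE(u)$, with equality in the limit because the interpolation costs $c_\pm\ln 2+O(\tau)$. Running the flow from these data up to a good time in $[0,\ell_\e]$ and using \eqref{eq:lower}, we see that $\gamma_\pm>-\infty$.

For the lower bound, fix small $\tau,r_0>0$. By \eqref{eq:excess} there is $r_\e\in[r_0e^{-C/\tau^2},r_0]$ such that $r_\e\int\exc\le\tau^2$ on all the circles $\partial D_{r_\e}(x_j^\e)$. Interpolating outwards, we get
\begin{align*}
E_\e(u_\e;D_{r_\e}(x_j^\e))\ge c_j\ln(r_\e/\e)+\gamma_{d_j}-C\tau .
\end{align*}
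Along a subsequence $r_\e\to r>0$, and the energy outside these disks is at least $E(u;\Omega_r)-o(1)$. Now let $\tau$ and $r_0$ tend to $0$.
\end{proof}

Next we write $\cE$ as a scalar functional. Let $\Omega$ be bounded, fix $a^0$, set $8\sigma=\sep(a^0)$, and take $\chi_j$ as in Proposition~\ref{p:traj}, with $\bar a=a^0$. Let $\chi_0=1-\sum\chi_j$, and let $\theta_j$ be the polar angle about $a_j^0$. Choose a smooth $u_*\colon\overline\Omega\setminus\{a_j^0\}\to\So$ with trace $g$, equal in $D_{3\sigma}(a_j^0)$ to $ie^{i\theta_j}$ if $d_j=1$ and to $e^{-i\theta_j}$ if $d_j=-1$. The function $\varpi(s)=\Psi(s)+2s$ is $\frac\pi2$-periodic. For $h\in H_0^1(\Omega)$ set
\begin{align*}
U_{\beta,h}=u_*\exp i\Big(\beta\chi_0+2h+\sum_{d_j=-1}\chi_j\,\varpi(\theta_j-h)\Big).
\end{align*}
The derivative of the phase with respect to $h$ is at least $1$. In $D_{2\sigma}(a_j^0)$ we have $\psi=\frac\pi2+2h$ if $d_j=1$, and $\psi=\Psi(\theta_j-h)$ if $d_j=-1$. For $a$ near $a^0$, the map $X_a(x)=x+\sum\chi_j(x)(a_j-a_j^0)$ is a diffeomorphism of $\overline\Omega$. Every element of $\cX(a)$, for the boundary datum $e^{i\beta}g$, equals $U_{\beta,h}\circ X_a^{-1}$ for a unique $h$. With $z=(a,\beta)$ we define
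\begin{align*}
\cF_z(h)=\cE(U_{\beta,h}\circ X_a^{-1})\in\R\cup\{+\infty\}.
\end{align*}
Integrating the last two terms of \eqref{eq:exact-} and \eqref{eq:exact+} against a radial cut-off, we find
\begin{align*}
\cF_z(h)=\text{const}+\int_\Omega\Big(\frac12B_2\nabla h\cdot\nabla h+B_1\cdot\nabla h+B_0\Big).
\end{align*}
The coefficients $B_k(x,z,h)$ are smooth for $x\neq a_j^0$ and periodic in $h$, and $B_2$ is uniformly positive definite. In $D_\sigma(a_j^0)$, the matrix $B_2$ is a smooth function of $(\theta_j,h)$ only, $B_1=0$, and
\begin{align*}
B_0=0\ \text{ if }d_j=-1,\qquad B_0=\delta r^{-2}\sin^22h\ \text{ if }d_j=1 .
\end{align*}

We call $h$ \emph{critical} if it corresponds to an element of $\cH(a)$. We shall use two classical facts on scalar problems. Local minimizers of $\int A(\varphi)\nabla\varphi\cdot\nabla\varphi$ are H\"older continuous \cite[Chapter~7]{Giu}. Bounded weak solutions of \eqref{eq:phase} are smooth, also up to a smooth boundary with smooth data, with local bounds on their derivatives in terms of their oscillation \cite[Chapter~4]{LU}. Thus $\cF_z$ has minimizers, by the direct method, and they are critical. The first two derivatives of $\cF_z(h)$ in $z$ are $O(1+\|\nabla h\|_{L^2}^2)$, so $z\mapsto\min\cF_z$ is locally Lipschitz and semiconcave. A variation of $a_j$ is an inner variation by a vector field which is constant near $a_j$, and a variation of $\beta$ adds a multiple of $\chi_0$ to the phase. So at a critical $h$, with map $u$ and local phase $\varphi$,
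\begin{align}\label{eq:dF}
\partial_{a_j}\cF_z(h)=-F_j(u),\qquad\partial_\beta\cF_z(h)=\int_{\partial\Omega}A\nabla\varphi\cdot\nu .
\end{align}
The smoothness up to $\partial\Omega$ used here is justified in the next proof.

\begin{lemma}\label{l:compact}
Let $z_k\to z_0=(a^0,\beta)$, and let $h_k$ be critical for $\cF_{z_k}$, with $\cF_{z_k}(h_k)\to\min\cF_{z_0}$. Then a subsequence converges to a minimizer $h_0$ of $\cF_{z_0}$ in $W^{1,s}(\Omega)$, for some $s=s(\delta)>2$. If $d_j=1$, then $h_k(a_j^0)=h_0(a_j^0)\in\frac\pi2\Z$ for large $k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:compact}]
By lower semicontinuity, a weak limit $h_0$ is a minimizer. Since the energies converge, $\nabla h_k$ converges strongly in $L^2$, and so does $r^{-1}\sin2h_k$ near the positive vortices. It suffices to prove that $\nabla h_k$ is uniformly bounded away from the vortices, and that $|\nabla h_k|\le Cr^{\gamma-1}$ near them, for some $\gamma=\gamma(\delta)>0$.

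Smooth solutions of \eqref{eq:phase} obey the maximum and minimum principles. Choosing a good circle, we get $\operatorname{osc}_{D_{r/2}(x)}\varphi\le C\|\nabla\varphi\|_{L^2(D_r(x))}$. Near $\partial\Omega$, this estimate with $r=\dist(x,\partial\Omega)$ and Poincar\'e's inequality bound the difference between $\varphi(x)$ and the nearest boundary value. So the phases have locally bounded oscillation in $\overline\Omega$ minus the vortices, which gives the first bound.

Near a vortex we use the variables $(t,\theta)$, $t=\ln r$, and $\nabla$ now denotes the gradient in these variables. The energy of each dyadic annulus is bounded, so $\nabla h_k$ and $\nabla^2h_k$ are uniformly bounded. By the strong convergence and interpolation, there is $t_1$ independent of $k$ such that $|\nabla h_k|$ is as small as we wish in $\{t<t_1\}$. The same holds for $|\sin2h_k|$ if $d_j=1$. We drop the index $k$.

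If $d_j=1$, then $h$ stays close to a constant $h_*\in\frac\pi2\Z$ in $\{t<t_1\}$, and
\begin{align*}
\dv(B_2\nabla h)=\tfrac12\partial_hB_2\nabla h\cdot\nabla h+2\delta\sin4h .
\end{align*}
Multiplying by $h-h_*$, we see that $\mathcal D(t)=\int_{-\infty}^t\int_0^{2\pi}\big(|\nabla h|^2+(h-h_*)^2\big)$ satisfies $\mathcal D\le C\mathcal D'$.

If $d_j=-1$, the Lagrangian is $\frac12B(\theta-h)\nabla h\cdot\nabla h$, where $B$ is the matrix of $q^2A$ in the polar frame. Since $\nabla h$ is small, we can take $t$ and $\vartheta=\theta-h$ as independent variables. The Lagrangian becomes
\begin{align*}
\frac{B(\vartheta)\nabla h\cdot\nabla h}{2(1+\partial_\vartheta h)},
\end{align*}
which no longer depends on $h$ itself. Its Euler-Lagrange equation is $\dv\mathbf b=0$, with $|\mathbf b|\le C|\nabla h|$ and $\mathbf b\cdot\nabla h\ge C^{-1}|\nabla h|^2$. The flux of $\mathbf b$ through the circles $\{t=\text{const}\}$ is constant, and it vanishes because $\nabla h\in L^2$. When we multiply the equation by $h$, we may therefore subtract the mean of $h$ in each boundary term. Poincar\'e's inequality gives $\mathcal D\le C\mathcal D'$ again, now for $\mathcal D(t)=\int_{-\infty}^t\int_0^{2\pi}|\nabla h|^2$.

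In both cases $\mathcal D$ decays exponentially as $t\to-\infty$, uniformly in $k$. By interpolation, so does $\sup_\theta|\nabla h|$.
\end{proof}

Let $\mathfrak h$ be the Hilbert space of those $w\in H_0^1(\Omega)$ such that $w/|x-a_j^0|\in L^2$ whenever $d_j=1$. The space $C_c^\infty(\Omega\setminus\{a_j^0\})$ is dense in it. For $h\in W^{1,s}(\Omega)$, the second variation
\begin{align*}
Q_{z,h}(w)=\int_\Omega&\Big(B_2\nabla w\cdot\nabla w+2w\,(\partial_hB_2\nabla h+\partial_hB_1)\cdot\nabla w\\
&+w^2\big(\tfrac12\partial_h^2B_2\nabla h\cdot\nabla h+\partial_h^2B_1\cdot\nabla h+\partial_h^2B_0\big)\Big)
\end{align*}
is a bounded form on $\mathfrak h$. By the H\"older and Sobolev inequalities it depends continuously, in norm, on $z$ and on $h\in W^{1,s}$. Near a positive vortex $\partial_h^2B_0=8\delta r^{-2}\cos4h$. Hence, at a minimizer $h_0$, the form $Q_{z_0,h_0}$ is nonnegative and is a compact perturbation of a coercive form. We call $z_0=(a^0,\beta)$ \emph{nondegenerate} if the minimizer is unique and $Q_{z_0,h_0}$ is coercive.

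\begin{lemma}\label{l:generic}
The pair $(a^0,\beta)$ is nondegenerate for a.e.\ $\beta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:generic}]
We write $\cF_\beta$ for $\cF_{(a^0,\beta)}$. The semiconcave function $\phi(\beta)=\min\cF_\beta$ has a second-order Taylor expansion at a.e.\ $\beta$. Fix such a $\beta$. Every minimizer $h$ satisfies $\partial_\beta\cF_\beta(h)=\phi'(\beta)$.

Suppose that there are two minimizers. Their minimum and their maximum are also minimizers, so we may assume that they are ordered. The difference $\varphi_2-\varphi_1\ge0$ of their phases solves a linear elliptic equation in $\Omega\setminus\{a_j^0\}$ and vanishes on $\partial\Omega$. By the strong maximum principle and Hopf's lemma, $A\nabla(\varphi_2-\varphi_1)\cdot\nu<0$ on $\partial\Omega$. This contradicts \eqref{eq:dF}. So the minimizer $h_0$ is unique.

Suppose that $Q=Q_{z_0,h_0}$ is not coercive. Then $Q(w)=0$ for some $w\ne0$, and we may replace $w$ by $|w|$. The corresponding variation $\dot\varphi\ge0$ of the phase solves the linearization of \eqref{eq:phase} and vanishes on $\partial\Omega$. An integration by parts and Hopf's lemma give
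\begin{align*}
D_h\partial_\beta\cF_\beta(h_0)[w]=\int_{\partial\Omega}A\nabla\dot\varphi\cdot\nu<0 .
\end{align*}
For $\tilde w\in C_c^\infty(\Omega\setminus\{a_j^0\})$, the inequality $\phi(\beta+t)\le\cF_{\beta+t}(h_0+t\tilde w)$ implies
\begin{align*}
\phi''(\beta)\le\partial_\beta^2\cF_\beta(h_0)+2D_h\partial_\beta\cF_\beta(h_0)[\tilde w]+Q(\tilde w).
\end{align*}
By density this holds for all $\tilde w\in\mathfrak h$. Large multiples of $w$ give a contradiction.
\end{proof}

\begin{lemma}\label{l:branch}
If $z_0$ is nondegenerate, then $a$ is regular for the boundary datum $e^{i\beta}g$ whenever $(a,\beta)$ is close to $z_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:branch}]
Consider the pairs $(z,h)$ such that $|z-z_0|<\eta$, $h$ is critical for $\cF_z$, and $\cF_z(h)<\min\cF_z+\eta$. By Lemma~\ref{l:compact}, if $\eta$ is small, all such $h$ are close to $h_0$ in $W^{1,s}$ and agree with $h_0$ at the positive vortices. For two such pairs $(z,h)$ and $(z',h')$, the difference $w=h-h'$ belongs to $\mathfrak h$. By density it is an admissible test function in both equations, so
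\begin{align*}
0=D\cF_z(h)[w]-D\cF_{z'}(h')[w]\ge\int_0^1Q_{z,h'+tw}(w)\,dt-C|z-z'|\,\|w\|_{\mathfrak h}.
\end{align*}
These forms are uniformly coercive, hence $\|h-h'\|_{\mathfrak h}\le C|z-z'|$. In particular, for each $z$ the only such $h$ is the minimizer $h_z$, and $z\mapsto\partial_z\cF_z(h_z)$ is Lipschitz. Finally,
\begin{align*}
\min\cF_{z'}\le\min\cF_z+\partial_z\cF_z(h_z)\cdot(z'-z)+C|z'-z|^2,
\end{align*}
and the same holds with $z$ and $z'$ exchanged. So $\min\cF_z$ is $C^{1,1}$, with gradient $\partial_z\cF_z(h_z)$, and \eqref{eq:dF} gives $F=-\nabla\cW$.
\end{proof}

\section{The stress-energy tensor and conservation laws}\label{s:stress}

The following identities are equivalent, up to a null Lagrangian, to those of \cite[Section~5]{KLS}. Let $u$ be smooth, $f=\cL u-\e^{-2}\nabla W(u)$ and $T_\e=(\nabla u)^\top S(\nabla u)-e_\e(u)\Id$. Divergences are taken row by row, so that $\cL u=\dv S(\nabla u)$. The product rule gives
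\begin{align}\label{eq:divT}
\dv T_\e=(\nabla u)^\top f,\qquad\tr T_\e=-2\e^{-2}W(u).
\end{align}
Applying the divergence theorem to $T_\e^\top(x-x_0)$ in $D=D_r(x_0)$, we get
\begin{align}\label{eq:poho}
\frac2{\e^2}\int_DW(u)=-r\int_{\partial D}\nu\cdot T_\e\nu+\int_Df\cdot\nabla u\,(x-x_0).
\end{align}
The rotated map $u_\alpha(x)=e^{-i\alpha}u(e^{i\alpha}x)$ satisfies $e_\e(u_\alpha)(x)=e_\e(u)(e^{i\alpha}x)$. Differentiating at $\alpha=0$ gives, with $x^\perp=ix$,
\begin{align}\label{eq:torque}
\dv\big(T_\e^\top x^\perp-S(\nabla u)^\top iu\big)=(\nabla u\,x^\perp-iu)\cdot f .
\end{align}

\begin{proposition}\label{p:sum}
If $\Omega=\R^2$, every $u\in\cH(a)$ satisfies
\begin{align*}
\sum_jF_j(u)=0,\qquad\sum_ja_j\times F_j(u)=0,\qquad\sum_ja_j\cdot F_j(u)=-c_* .
\end{align*}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:sum}]
Here $|u|=1$ and $f$ is parallel to $u$. By \eqref{eq:divT} and \eqref{eq:torque}, the rows of $T$ and the fields $T^\top x$ and $T^\top x^\perp-S(\nabla u)^\top iu$ are divergence-free away from the $a_j$. Since $\nabla u\in L^2$ near infinity, there are radii $R\to\infty$ with $R\int_{\partial D_R}|\nabla u|^2\to0$. Along them, the fluxes of all these fields tend to $0$. So for each field, the fluxes through the small circles $\partial D_r(a_j)$ add up to zero. For $T$ this is the first identity.

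Near $a_j$ write $x=a_j+y$. The contributions of $a_j$ to the fluxes of the other two fields are $-a_j\cdot F_j$ and $-a_j\times F_j$. To compute the remaining parts, choose radii $r\to0$ with $r\int_{\partial D_r(a_j)}\exc_{d_j}(u)\to0$. By Lemma~\ref{l:circle} we may replace $u$ by a homogeneous vortex $\xi$. Since $\partial_r\xi=0$, the flux of $T(\xi)^\top y$ is $-r\int_{\partial D_r}e(\xi)=-c_j$. The flux of $T(\xi)^\top y^\perp-S(\nabla\xi)^\top i\xi$ is
\begin{align*}
\int_{\partial D_r}(\partial_\theta\xi-i\xi)\cdot S(\nabla\xi)e_r .
\end{align*}
In degree $1$ the integrand vanishes. In degree $-1$ the integral equals $\int_0^{2\pi}H'(\psi)\partial_\theta\psi\,d\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
The relations of Proposition~\ref{p:sum} are affine in $F$, so by \eqref{eq:law} they hold for $(m_j\dot a_j)$. These are the three stated laws. The last one forces $T_*<\infty$, and then $\sep(a(t))\to0$. For a pair, the three laws determine both velocities, and they give
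\begin{align*}
\frac d{dt}|a_+-a_-|^2=-2(c_++c_-)\Big(\frac1{m_+}+\frac1{m_-}\Big).
\end{align*}
With Theorem~\ref{t:main}(iii) this yields $T_*$, and the conservation of $m_+a_++m_-a_-$ yields the meeting point. The limit does not depend on the subsequence, so the whole family converges.
\end{proof}

\end{document}
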